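\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\bn}{\bar\nabla}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Index bounds area in codimension two]
{The Morse index bounds the area\\ of minimal surfaces in the four-sphere}
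\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the area of a closed immersed minimal surface in the round
four-sphere, or in any conformal metric of positive scalar curvature, is at
most polynomial in its Morse index, whatever the topology of the surface.
We derive a compactness theorem in codimension two under a sole index bound.
\end{abstract}

\maketitle

\section{Introduction}

The complexity of a minimal surface can be measured by its area, by its
topology or by its Morse index. In three-manifolds of positive scalar
curvature the index dominates the other two. This was proved for connected
embedded surfaces by Chodosh--Ketover--Maximo \cite{CKM} in the closed case,
and by Carlotto--Franz \cite{CF} in the free boundary case. The latter work
also shows that none of the converse implications holds. More recently,
Caniato \cite{Can} obtained bounds that are linear in the index for closed,
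connected, orientable, two-sided immersions.

All of these results concern hypersurfaces. The arguments in \cite{CKM,CF}
start from the curvature estimate for stable surfaces, and those in \cite{Can}
exploit the fact that the Jacobi operator is scalar. Both tools disappear in
codimension two, where complex curves are stable and can be arbitrarily
curved. The conclusion can fail as well: smooth algebraic curves in
$\mathbb{CP}^2$ have index zero and unbounded area, although the ambient
sectional curvature is positive. One is thus led to ask whether the index
controls the area even in the simplest model, the round $S^4$.

We show that it does. In fact, within the conformal class of the round metric
$g_0$, the curvature condition that works in dimension three is sufficient.

\begin{theorem}\label{thm:area}
There is a universal constant $\gamma$ with the following property. Let $g$ be
a metric on $S^4$ that is conformal to $g_0$ and has positive scalar
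curvature. Then there exists $C=C(g)$ such that every closed immersed minimal
surface $\Sigma$ in $(S^4,g)$ satisfies
\[
\area(\Sigma)\le C\,(1+\ind(\Sigma))^{\gamma}.
\]
\end{theorem}

The surface need not be embedded, orientable or connected, and its genus is
arbitrary. To our knowledge, no bound on the area in terms of the index alone,
effective or not, was available for $g=g_0$.

\begin{remark}
The independence of the genus is the main point. In the round sphere, the test
fields of Simons \cite{Sim} show that the number of Laplace eigenvalues of
$\Sigma$ below $2$ is at most $5\ind(\Sigma)$. For connected orientable
surfaces, Korevaar's inequality \cite{Kor} then gives
$\area(\Sigma)\le C(1+\mathrm{genus}(\Sigma))(1+\ind(\Sigma))$. Much more is
known for special classes, such as two-spheres \cite{Eji} and superminimal
surfaces \cite{MU}. In the opposite direction, Ejiri--Micallef \cite{EM} bound
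the index linearly by area and genus.
\end{remark}

\begin{remark}
The assumption on the scalar curvature cannot be dropped. Any embedded torus
$T\subset S^4$ is minimal for some conformal metric. Multiply that metric by a
factor equal to $\exp(\Lambda\dist(\cdot,T)^2)$ near $T$. For large $\Lambda$
the integrand of the second variation becomes pointwise positive, so all
finite covers of $T$ are stable.
\end{remark}

Our analysis also limits the set where curvature can concentrate. We obtain
the following partial counterpart of the compactness theorems in
\cite{Sha,CKM}.

\begin{theorem}\label{thm:cpt}
There is a universal constant $\delta>0$ with the following property. Let $g$
be as in Theorem~\ref{thm:area}, and let $\Sigma_j$ be closed immersed minimal
surfaces in $(S^4,g)$ with uniformly bounded index. Then a subsequence
converges to a stationary integral varifold. Outside a closed set
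$\cK\subset S^4$ of Hausdorff dimension at most $2-\delta$, the limit is a
smooth immersed minimal surface and the convergence is locally smooth and
graphical, with finite multiplicity.
\end{theorem}

By reflection we get a free boundary statement, which applies in particular to
the round hemisphere.

\begin{corollary}\label{cor:fb}
Let $g$ be as in Theorem~\ref{thm:area}, and assume that it is invariant under
reflection across an equator. Then the estimate of Theorem~\ref{thm:area}
holds for all compact immersed free boundary minimal surfaces in either of the
corresponding hemispheres.
\end{corollary}

\begin{remark}
Two questions are left open. We do not know whether the index bounds the
genus as well. Nor do we determine the best exponent: unions of great spheres
show that $\gamma\ge1$, while our proof gives a large value.
\end{remark}

\subsection{Degeneration analysis via harmonic spinors}

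We replace the missing curvature estimate by a study of the Dirac operator $D$
acting on ambient spinors along $\Sigma$. Let $I=\ind(\Sigma)$.

Pairing a spinor on $\Sigma$ with the twistor spinors of $S^4$ produces normal
variations. When we sum their second variations, the second fundamental form
cancels; this is where codimension two is used. The outcome is a family of
weighted inequalities for $D$, one for each center and each scale, all valid
on a single subspace of codimension at most $16I$. Dually, $D$ satisfies
Hardy-type inequalities modulo a space $\cX$ of at most $16I$ spinors. These
spinors can be taken harmonic on any given ball where $\Sigma$ is stable. We
then proceed in two steps.

\begin{description}
\item[Macroscopic behavior] The constant in the Hardy inequality is exactly
the one needed for a three circles theorem on the dual of $\cX$. As a result,
if an element of $\cX$ concentrates near a point at some small scale, then
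some element of $\cX$ grows at a definite polynomial rate towards that point.
\item[Microscopic behavior] The Hardy inequality fails on every non-flat
minimal disc in $\R^4$. Hence $\cX$ has to concentrate near every point of
large curvature.
\end{description}

A space of bounded dimension can display such growth only near a small
fraction of $\Sigma$. So most of the surface has controlled curvature. On that
part the density of an orthonormal basis of $\cX$ is bounded from below, and
integration gives the area bound.

Averaging the second variation over ambient fields goes back to Simons
\cite{Sim} and Lawson--Simons \cite{LS}. Its combination with a dimension
count is due to Ros \cite{Ros}; see also \cite{ACS}. The link between
stability in codimension two and Cauchy--Riemann operators was found by
Micallef \cite{Mic}. His theorem on stable surfaces in $\R^4$ has recently
been freed from the parabolicity assumption \cite{R4}; see also \cite{LW}, and
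Stryker's spinorial proof \cite{Str} of the stable Bernstein theorem in
$\R^3$. These are the results closest in spirit to Section~\ref{sec:var},
although we do not use them. The use of conformal weights for Dirac operators
originates with Hijazi \cite{Hij}. The count of disjoint unstable balls and
the point picking are standard, cf.\ \cite{Sha,CKM,CF}.

\subsection{Structure of the article}

Section~\ref{sec:not} fixes the notation. The weighted inequalities are proved
in Section~\ref{sec:var}. Sections~\ref{sec:macro} and~\ref{sec:micro} contain
the two steps described above, and Section~\ref{sec:proofs} the proofs of the
main results.

\section{Notation and definitions}\label{sec:not}

\subsection{Basic notation}

We view $(S^4,g_0)$ as the unit sphere in $\R^5$ and write $g=\lambda^2g_0$.
After scaling $g$ we may assume $\lambda\ge1$. We denote by $R>0$ the scalar
curvature of $g$ and set $c_0=\frac1{12}\min R$. Unless otherwise stated,
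$c$ and $C$ are positive constants depending only on $g$.

For $x\in S^4$ let $\rho_x(z)=|z-x|$ be the chordal distance, and let
$B_r(x)=\{\rho_x<r\}$. The $g$-gradient of $\rho_x$ has length at most
$1/\lambda$. For $s>0$ we define
\begin{equation}\label{eq:weights}
h=h_{x,s}=\lambda\,(s+\rho_x^2),\qquad
m=m_{x,s}=\frac{s}{s+\rho_x^2},\qquad
\tau=\tau_s=\sqrt{s(s+4)}.
\end{equation}
The metric $\hat g=\tau^2h^{-2}g$ is round, of curvature one. Indeed, write
$s=(1-b)^2/b$ with $b\in(0,1)$. Then $\hat g=(1-b^2)^2|z-bx|^{-4}g_0$, which
is the pull-back of $g_0$ by a M\"obius transformation.

Let $P=\frac12(\mathrm{Ric}-\frac R6g)$ be the Schouten tensor of $g$, so that
$\tr P=R/6$, and let $\bn$ be the Levi-Civita connection. The Schouten tensor
of $\hat g$ is $\hat g/2$. Its transformation law under conformal changes
therefore gives
\begin{equation}\label{eq:hess}
\bn^2h=-hP+\frac{|\bn h|^2+\tau^2}{2h}\,g .
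\end{equation}
Since $g$ is conformally flat, in any orthonormal frame the sectional
curvatures are $\bar K_{ab}=P_{aa}+P_{bb}$, and $\bar R_{1234}=0$.

\subsection{Minimal surfaces}

Let $X:\Sigma\to(S^4,g)$ be a minimal immersion of a closed surface. Ambient
objects are pulled back by $X$ without further mention. Integrals are taken
over $\Sigma$ with respect to the induced area. We use local orthonormal
frames $e_1,e_2$ (tangent, index $i$) and $e_3,e_4$ (normal, index $\alpha$).
We write $A$ for the second fundamental form, $A^\alpha$ for the shape
operators, and $K=\bar K_{12}-\frac12|A|^2$ for the Gauss curvature.

The second variation along a normal field $V$ is
\[
Q(V)=\int|\nabla^\perp V|^2-|\la A,V\ra|^2-\sum_i\la\bar R(V,e_i)e_i,V\ra .
\]
The index $I=\ind(\Sigma)$ is the maximal dimension of a space on which $Q$ is
negative definite. We call a ball $B\subset S^4$ \emph{stable} if $Q\ge0$ on
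fields compactly supported in $X^{-1}(B)$. There are at most $I$ pairwise
disjoint unstable balls.

By the monotonicity formula,
\begin{equation}\label{eq:mono}
\area(X^{-1}(B_r(x)))\le Cr^2\area(\Sigma)\quad\text{for all $x$ and $r$}.
\end{equation}
The same formula bounds the left-hand side from below by $cr^2$ when
$x\in X(\Sigma)$ and $r\le1$. Summing \eqref{eq:mono} over dyadic annuli gives
\begin{equation}\label{eq:log}
\int\frac1{r^2+\rho_x^2}\le C\area(\Sigma)\log\frac2r
\quad\text{for all $x$ and $0<r\le1$}.
\end{equation}

\subsection{Spinors}

We refer to \cite{LM,BFGK} for the facts recalled here. Let $\Sp$ be the
complex spinor bundle of $(S^4,g)$, regarded as a real bundle of rank $8$ with
its real inner product. Clifford multiplication is written as juxtaposition.
Vectors act skew-symmetrically, and $vv'+v'v=-2\la v,v'\ra$.

A \emph{twistor spinor} is a section $\sigma$ for which there is a section
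$\xi$ with $\bn_v\sigma=v\xi$ for all $v$. On a connected four-manifold these
form a vector space $\cT$ of real dimension at most $16$.

\begin{lemma}\label{lem:frame}
For all $x\in S^4$, $s>0$ and $\mu\in\{\pm\frac12\}$ there are
$\sigma_1,\dots,\sigma_8\in\cT$ such that the sections $h^{-1/2}\sigma_j$ form
an orthonormal frame of $\Sp$ and
\[
\bn_v\sigma_j=v\,(w+\theta)\,\sigma_j,\qquad\text{where}\quad
w=-\frac{\bn h}{2h},\quad\theta=\frac{\mu\tau}{h}.
\]
\end{lemma}

\begin{proof}
Write $\hat g=e^{2u}g$, with $e^u=\tau/h$. Under the standard isometric
identification of the spinor bundles, Clifford multiplication by $v$ for
$\hat g$ is $e^uv$, and
\[
\hat\nabla_v=\bn_v-\tfrac12v\,\bn u-\tfrac12\,du(v).
\]
The unit sphere $(S^4,\hat g)$ has an orthonormal frame of Killing spinors,
$\hat\nabla_v\hat\sigma_j=\mu e^uv\hat\sigma_j$. The sections
$\sigma_j=h^{1/2}\hat\sigma_j$ have the required properties.
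\end{proof}

On $X^*\Sp$ we also use the connection $\nabla$ induced by the tangent and
normal connections of $\Sigma$. Set $B_i^\alpha=e_\alpha A^\alpha(e_i)$, with
no summation. The spinorial Gauss formula reads
\begin{equation}\label{eq:gauss}
\bn_i=\nabla_i-\tfrac12(B_i^3+B_i^4).
\end{equation}
Since $A^\alpha$ is symmetric and trace-free, we have
\begin{equation}\label{eq:tracefree}
\sum_ie_iB_i^\alpha=0 .
\end{equation}
The Dirac operator of $\Sigma$ is therefore
\[
D=\sum_ie_i\bn_i=\sum_ie_i\nabla_i .
\]
It is elliptic and self-adjoint, and it is defined whether or not $\Sigma$ is
orientable. The Lichnerowicz formula is
\begin{equation}\label{eq:lich}
D^2=\nabla^*\nabla+\tfrac12K+\tfrac12\kappa\omega,\qquad
\omega=e_1e_2e_3e_4,\quad\kappa=\la R^\perp(e_1,e_2)e_3,e_4\ra .
\end{equation}
By the Ricci equation and $\bar R_{1234}=0$,
\begin{equation}\label{eq:ricci}
\kappa=\la A^4e_1,A^3e_2\ra-\la A^3e_1,A^4e_2\ra .
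\end{equation}
A spinor $\chi$ is \emph{harmonic} on an open set if $D\chi=0$ there.

\section{Second variation along twistor spinors}\label{sec:var}

\subsection{A trace identity}

For $\psi\in H^1(X^*\Sp)$ and $\sigma\in\cT$ we define the normal field
\[
V_{\psi,\sigma}=\sum_\alpha\la e_\alpha\psi,\sigma\ra\,e_\alpha .
\]

\begin{proposition}\label{prop:trace}
With $\sigma_1,\dots,\sigma_8$ as in Lemma~\ref{lem:frame}, we have
\[
\frac12\sum_{j=1}^8Q(V_{\psi,\sigma_j})
=\int h|D\psi|^2-2\mu\tau\la D\psi,\psi\ra-\frac R6\,h|\psi|^2 .
\]
\end{proposition}

\begin{proof}
By density we may assume that $\psi$ is smooth. Write $V_j=V_{\psi,\sigma_j}$.

\smallskip\noindent\textbf{Step 1.} \emph{Terms of order zero.} We have
\begin{equation}\label{eq:VV}
\sum_j\la V_j,e_\alpha\ra\la V_j,e_\beta\ra
=h\la e_\alpha\psi,e_\beta\psi\ra=h|\psi|^2\delta_{\alpha\beta},
\end{equation}
and $\sum_{i,\alpha}\bar K_{i\alpha}=2\tr P=R/3$. Hence
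\begin{equation}\label{eq:step1}
\frac12\sum_jQ(V_j)=\int\frac12\sum_j|\nabla^\perp V_j|^2
-\Big(\frac{|A|^2}2+\frac R6\Big)h|\psi|^2 .
\end{equation}

\smallskip\noindent\textbf{Step 2.} \emph{The gradient term.} We compute at a
point where $\nabla^\perp e_\alpha=0$, so that $\bn_ie_\alpha=-A^\alpha(e_i)$.
The adjoint of $e_i(w+\theta)$ is $(w-\theta)e_i$. Thus
\[
\la\nabla_i^\perp V_j,e_\alpha\ra
=\la\bn_i(e_\alpha\psi)+(w-\theta)e_ie_\alpha\psi,\ \sigma_j\ra .
\]
We sum the squares over $j$ and apply the isometry $-e_\alpha$ to the first
entry. This gives
$\sum_j|\nabla^\perp V_j|^2=h\sum_{i,\alpha}|T_i^\alpha|^2$, where
\[
T_i^\alpha=\bn_i\psi+B_i^\alpha\psi+e_\alpha(w-\theta)e_\alpha e_i\psi .
\]
Write $w=w^\top+w_3e_3+w_4e_4$, and set $\tilde w=-w_3e_3+w_4e_4$ and
$E_i=\frac12(B_i^3-B_i^4)$. Then
$e_\alpha(w-\theta)e_\alpha=w^\top+\theta\pm\tilde w$, with the upper sign for
$\alpha=3$ and the lower sign for $\alpha=4$. By \eqref{eq:gauss},
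\[
T_i^\alpha=\big(\nabla_i\psi+(w^\top+\theta)e_i\psi\big)
\pm\big(E_i\psi+\tilde we_i\psi\big).
\]
By \eqref{eq:tracefree},
$\sum_i\la E_i\psi,\tilde we_i\psi\ra
=-\la\tilde w\sum_ie_iE_i\psi,\psi\ra=0$. Therefore
\begin{equation}\label{eq:T}
\frac12\sum_{i,\alpha}|T_i^\alpha|^2
=\sum_i|\nabla_i\psi+(w^\top+\theta)e_i\psi|^2
+\sum_i|E_i\psi|^2+2|\tilde w|^2|\psi|^2 .
\end{equation}

For tangent vectors $v,v'$ one has
$vv'=-\la v,v'\ra+(v_1v_2'-v_2v_1')e_1e_2$, and $e_3e_4$ is skew-symmetric.
Together with \eqref{eq:ricci}, this gives
\[
\sum_i\la B_i^3\psi,B_i^4\psi\ra
=\sum_i\la\psi,A^3(e_i)A^4(e_i)e_3e_4\psi\ra=-\kappa\la\omega\psi,\psi\ra .
\]
Hence
$\sum_i|E_i\psi|^2=\frac14|A|^2|\psi|^2+\frac12\kappa\la\omega\psi,\psi\ra$.
The mixed term in the first sum of \eqref{eq:T} is
\[
2\sum_i\la\nabla_i\psi,(w^\top+\theta)e_i\psi\ra
=-2\la w^\top D\psi,\psi\ra-4\la\nabla_{w^\top}\psi,\psi\ra
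-2\theta\la D\psi,\psi\ra .
\]
We insert the values of $w$ and $\theta$, and denote by $\nabla h$ the
tangential gradient. We find
\begin{equation}\label{eq:step2}
\begin{split}
\frac12\sum_j|\nabla^\perp V_j|^2={}&h|\nabla\psi|^2
+\la(\nabla h)D\psi,\psi\ra+2\la\nabla_{\nabla h}\psi,\psi\ra
+\frac h2\kappa\la\omega\psi,\psi\ra\\
&-2\mu\tau\la D\psi,\psi\ra
+\Big(\frac{|\bn h|^2+\tau^2}{2h}+\frac h4|A|^2\Big)|\psi|^2 .
\end{split}
\end{equation}

\smallskip\noindent\textbf{Step 3.} \emph{Integration by parts.} Applying
\eqref{eq:lich} to $\psi$ and pairing with $h\psi$ yields
\[
\int h|D\psi|^2-\la(\nabla h)D\psi,\psi\ra
=\int h|\nabla\psi|^2+\la\nabla_{\nabla h}\psi,\psi\ra
+\frac h2K|\psi|^2+\frac h2\kappa\la\omega\psi,\psi\ra .
\]
Moreover $\int\la\nabla_{\nabla h}\psi,\psi\ra=-\frac12\int|\psi|^2\Delta h$.
So the first line on the right of \eqref{eq:step2} integrates to
$\int h|D\psi|^2-\frac12(\Delta h+hK)|\psi|^2$. In view of \eqref{eq:step1},
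the total coefficient of $|\psi|^2$ is
\[
-\frac12\Delta h+\frac{|\bn h|^2+\tau^2}{2h}
-\frac h2\Big(K+\frac{|A|^2}2\Big)-\frac R6h .
\]
Since $\Sigma$ is minimal, \eqref{eq:hess} gives
$\Delta h=-h\bar K_{12}+(|\bn h|^2+\tau^2)/h$. By the Gauss equation the first
three terms cancel.
\end{proof}

\subsection{Hardy inequalities modulo finitely many spinors}

From now on we use the norms
\[
\|\psi\|_{x,s}^2=\int\frac{|\psi|^2}{h_{x,s}} ,
\]
with associated inner product $(\cdot,\cdot)_{x,s}$ and distance
$\dist_{x,s}$. The essential feature of the next statement is that $\cX$ does
not depend on $x$ or $s$.

\begin{proposition}\label{prop:hardy}
Assume that $B_{3L}(x_0)$ is stable, and let
$\Sigma_0=X^{-1}(\{\rho_{x_0}\le2L\})$. Then there is a vector space $\cX$ of
smooth sections of $X^*\Sp$, harmonic on $X^{-1}(B_{2L}(x_0))$, with
$\dim\cX\le16I$ and with the following property. For all $x\in S^4$, all $s>0$
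and all $\psi\in H^1$ supported in $\Sigma_0$,
\begin{align}
\tau_s^2\,\dist_{x,s}(\psi,\cX)^2&\le\int h_{x,s}|D\psi|^2,\label{eq:H1}\\
c_0\,\dist_{x,s}(\psi,\cX)^2&\le\|D\psi\|_{x,s}^2 .\label{eq:H2}
\end{align}
\end{proposition}

\begin{proof}
\textbf{Step 1.} Let $Q_0(V)=Q(V)+c_0\int|V|^2$. We claim that there are
smooth normal fields $W_1,\dots,W_k$, with $k\le I$, that vanish on $\Sigma_0$
and such that $Q_0\ge0$ on their $L^2$-orthogonal complement.

Choose a smooth function $\beta\ge0$ on $\Sigma$ whose zero set is $\Sigma_0$.
For large $\Lambda$ the form $Q_1(V)=Q_0(V)+\Lambda\int\beta|V|^2$ is positive
definite. Otherwise, by Rellich's theorem, we would find $V\in H^1$ with
$\int|V|^2=1$, $\beta V=0$ and $Q(V)\le-c_0$, against the stability of
$B_{3L}(x_0)$.

Fix such a $\Lambda$. Then $Q_1$ is equivalent to the square of the $H^1$
norm, and $b(V)=\Lambda\int\beta|V|^2$ is compact with respect to it. We
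diagonalize $b$ with respect to $Q_1$, and let $V^1,\dots,V^k$ be the
eigenfields with eigenvalue larger than $1$. They are smooth. The form
$Q_0=Q_1-b$ is negative definite on their span, so $k\le I$. It is
non-negative on their $b$-orthogonal complement. The claim holds with
$W_l=\beta V^l$.

\smallskip\noindent\textbf{Step 2.} Let $\Gamma$ be the span of the spinors
$W_l\sigma$, for $1\le l\le k$ and $\sigma\in\cT$. Let $\cV\subset H^1$ be the
space of spinors that are $L^2$-orthogonal to $\Gamma$. It has codimension at
most $16I$, and it contains every $\psi$ supported in $\Sigma_0$.

Since $\la V_{\psi,\sigma},W_l\ra=-\la\psi,W_l\sigma\ra$, we have
$Q_0(V_{\psi,\sigma})\ge0$ for all $\psi\in\cV$ and $\sigma\in\cT$. We apply
Proposition~\ref{prop:trace} with both values of $\mu$, and use \eqref{eq:VV}
and $R/6\ge2c_0$. This gives, for all $x$ and $s$,
\begin{equation}\label{eq:kato}
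\tau\Big|\int\la D\psi,\psi\ra\Big|+c_0\int h|\psi|^2\le\int h|D\psi|^2
\qquad\text{for all }\psi\in\cV .
\end{equation}

In particular $D$ is injective on $\cV$. The operator $D:H^1\to L^2$ is
Fredholm of index zero, so $D\cV$ is closed and has codimension at most $16I$.
We let $\cX$ be its $L^2$-orthogonal complement. If $\chi\in\cX$, the
functional $\psi\mapsto\int\la\chi,D\psi\ra$ vanishes on $\cV$. Thus
$D\chi\in\Gamma$ in the weak sense. It follows that $\chi$ is smooth, and
harmonic on $X^{-1}(B_{2L}(x_0))$.

\smallskip\noindent\textbf{Step 3.} Let $\psi\in\cV$. Let $\chi$ be its
$(\cdot,\cdot)_{x,s}$-orthogonal projection onto $\cX$, and set
$d=\|\psi-\chi\|_{x,s}$. The spinor $(\psi-\chi)/h$ is $L^2$-orthogonal to
$\cX$, so it equals $D\psi'$ for some $\psi'\in\cV$. We then have
\[
d^2=\int h|D\psi'|^2=\int\la\psi,D\psi'\ra=\int\la D\psi,\psi'\ra .
\]
The form $\int\la D\cdot,\cdot\ra$ is symmetric. By \eqref{eq:kato} and
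polarization,
\[
\tau d^2\le\Big(\int h|D\psi|^2\Big)^{1/2}d,
\]
which gives \eqref{eq:H1}. By the Cauchy--Schwarz inequality and
\eqref{eq:kato},
\[
d^2\le\|D\psi\|_{x,s}\Big(\int h|\psi'|^2\Big)^{1/2}
\le c_0^{-1/2}\,\|D\psi\|_{x,s}\,d,
\]
which gives \eqref{eq:H2}.
\end{proof}

\section{Macroscopic behavior}\label{sec:macro}

In this section we assume that $B_{3L}(x_0)$ is stable, with $L\le1$, and we
let $\cX$ be given by Proposition~\ref{prop:hardy}. We fix $x\in B_L(x_0)$ and
omit it from the notation. Our aim is to compare the norms $\|\cdot\|_s$ on
$\cX$ at different scales. The comparison is simplest for the dual norms.

\begin{lemma}\label{lem:convex}
Let $\ell\ne0$ be a linear functional on $\cX$. Let $\chi_s\in\cX$ represent
$\ell$ with respect to $(\cdot,\cdot)_s$, and let $Z(s)=\|\chi_s\|_s^2$ be the
square of the dual norm of $\ell$. Then
\[
n(s):=s\frac{d}{ds}\log Z(s)=\frac{(m\chi_s,\chi_s)_s}{\|\chi_s\|_s^2},
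\]
and the function $n(s)+2s/L^2$ is non-decreasing on $(0,\infty)$.
\end{lemma}

\begin{proof}
We drop the subscript $s$ and denote $s\,d/ds$ by a dot. Let $\Pi$ be the
$(\cdot,\cdot)$-orthogonal projection onto $\cX$. By \eqref{eq:weights} we
have $(1/h)^{\cdot}=-m/h$ and $\dot m=m-m^2$.

Differentiating $(\chi,\chi')=\ell(\chi')$, for fixed $\chi'\in\cX$, we get
$\dot\chi=\Pi(m\chi)$. Since $Z=\ell(\chi)$, it follows that
\[
\dot Z=(m\chi,\chi),\qquad
\ddot Z=((m-2m^2)\chi,\chi)+2\|\Pi(m\chi)\|^2 .
\]
This proves the formula for $n$. Moreover
$\dot Z^2=(\Pi(m\chi),\chi)^2\le Z\|\Pi(m\chi)\|^2$. Hence
\begin{equation}\label{eq:ndot}
\begin{split}
Z\dot n=\ddot Z-\frac{\dot Z^2}{Z}
&\ge((m-2m^2)\chi,\chi)+\|\Pi(m\chi)\|^2\\
&=((m-m^2)\chi,\chi)-\dist(m\chi,\cX)^2 .
\end{split}
\end{equation}

Let $m_L=s/(s+L^2)$ and $\psi=(m-m_L)_+\,\chi$. This spinor is supported in
$\{\rho\le L\}$, where $\chi$ is harmonic, so
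$|D\psi|\le|\nabla m||\chi|$. From $|\nabla\rho|\le1/\lambda$ we obtain
\[
h|\nabla m|^2\le\frac{4s^2\rho^2}{\lambda(s+\rho^2)^3}
=\frac{4s\,(m-m^2)}{h}.
\]
Since $\tau^2\ge4s$, inequality \eqref{eq:H1} gives
\[
\dist(\psi,\cX)^2\le((m-m^2)\chi,\chi)\le Z/4 .
\]
Finally $\|m\chi-\psi\|\le m_L\sqrt Z$, and therefore
\[
\dist(m\chi,\cX)^2\le((m-m^2)\chi,\chi)+(m_L+m_L^2)Z .
\]
Together with \eqref{eq:ndot}, this gives $\dot n\ge-2m_L\ge-2s/L^2$.
\end{proof}

Let $\chi^1,\chi^2,\dots$ be an orthonormal basis of $\cX$ for the unweighted
$L^2$ product, and set $F=\sum_l|\chi^l|^2$. Then
\begin{equation}\label{eq:F}
\int F\le16I,\qquad\text{and}\qquad
|\chi|^2\le F\int|\chi|^2\quad\text{for all }\chi\in\cX .
\end{equation}

\begin{corollary}\label{cor:growth}
Let $\delta\in(0,1)$ and $0<s_0\le r^2\le\delta L^2/4$. Suppose that some
non-zero $\chi\in\cX$ satisfies
$(m_{s_0}\chi,\chi)_{s_0}\ge\delta\|\chi\|_{s_0}^2$. Then
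\[
\int\frac{F}{r^2+\rho_x^2}\ge c\Big(\frac Lr\Big)^{\delta}.
\]
\end{corollary}

\begin{proof}
We apply Lemma~\ref{lem:convex} to $\ell=(\chi,\cdot)_{s_0}$. Since
$n(s_0)\ge\delta$, we have $n\ge\delta/2$ on $[s_0,s_1]$, where
$s_1=\delta L^2/4$. Hence $Z(s_1)\ge(s_1/r^2)^{\delta/2}Z(r^2)$.

On the other hand,
$Z(s_1)=\ell(\chi_{s_1})\le Z(r^2)^{1/2}\|\chi_{s_1}\|_{r^2}$. Combining the
two inequalities, and using $h_{s_1}\le5\max\lambda$, we get
\[
\|\chi_{s_1}\|_{r^2}^2\ge\Big(\frac{s_1}{r^2}\Big)^{\delta/2}
\|\chi_{s_1}\|_{s_1}^2\ge c\Big(\frac Lr\Big)^\delta\int|\chi_{s_1}|^2 .
\]
The conclusion follows from \eqref{eq:F} and $\lambda\ge1$.
\end{proof}

\section{Microscopic behavior}\label{sec:micro}

We now show that the hypothesis of Corollary~\ref{cor:growth} holds at points
of large curvature. We begin with the Euclidean model.

Let $Y:S\to\R^4$ be a minimal immersion and let $p\in S$. Suppose that the
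intrinsic balls of radius less than $1$ about $p$ are relatively compact, and
that
\begin{equation}\label{eq:model}
Y(p)=0,\qquad|A|(p)=1,\qquad|A|\le2 .
\end{equation}
By standard interior estimates there is a universal $a\in(0,\frac18)$ with the
following property. A neighborhood of $p$, contained in the intrinsic ball of
radius $\frac12$, is the graph of a function $u$ over the disc of radius $2a$
in $T_pS$, and $u$ obeys universal $C^3$ bounds. We let $S_a$ be the part of
this graph where $|Y|\le a$.

\begin{lemma}\label{lem:euclid}
There are universal constants $t\in(0,\frac12)$ and $\delta_1\in(0,\frac12)$
with the following property. In the setting above, let $H=t^2+|Y|^2$. Then
$t^2/H\ge2\delta_1$ on $S_a$, and there is a non-zero Lipschitz spinor $\psi$
supported in $S_a$ such that
\[
\int_SH|D\psi|^2\le(1-2\delta_1)\,4t^2\int_S\frac{|\psi|^2}{H}.
\]
\end{lemma}

\begin{proof}
In this proof integrals are over $S_a$. All constants are universal, and in
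particular independent of $t$, which is chosen at the end.

\smallskip\noindent\textbf{Step 1.} \emph{Harmonic spinors whose norm peaks at
$p$.} Orient the graph, and let $\iota=e_1e_2$ and $\iota_0=\iota(p)$. With
$A_{ik}=A(e_i,e_k)$ we have $\partial_i\iota=A_{i1}e_2+e_1A_{i2}$, and so
\[
\sum_ie_i\,\partial_i\iota=-(A_{11}+A_{22})\,e_1e_2=0 .
\]
Hence, if $\xi_1,\dots,\xi_8$ is an orthonormal basis of constant spinors, the
spinors $\chi_j=\xi_j+\iota\iota_0^{-1}\xi_j$ are harmonic.

Non-scalar Clifford monomials are trace-free. The scalar part of
$\iota\iota_0^{-1}$ is $\la\iota,\iota_0\ra$, the Jacobian of the orthogonal
projection onto $T_pS$. Therefore
\[
\sum_j|\chi_j|^2=32f,\qquad f=\tfrac12(1+\la\iota,\iota_0\ra).
\]

\smallskip\noindent\textbf{Step 2.} \emph{A logarithmic divergence.} Write
$Y=(z,u(z))$, with $u(z)=\frac12A_p(z,z)+O(|z|^3)$. The form $A_p$ is
trace-free and of unit norm. So for unit vectors $v$ we have
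$|A_p(v,\cdot)|^2=\frac12$, and the mean value of $|A_p(v,v)|^2$ over the unit
circle is $\frac14$. We also have
$\la\iota,\iota_0\ra=1-\frac12|du|^2+O(|z|^4)$, while $Y^\perp$ is the normal
part of $(0,u-du(z))$. It follows that
\[
f=1-\tfrac18|z|^2+O(|z|^3),\qquad
|Y^\perp|^2=\tfrac14|A_p(z,z)|^2+O(|z|^5).
\]
Next,
\[
\operatorname{div}_S\Big(\frac Y{H^2}\Big)
=\frac{2\,(t^2+|Y^\perp|^2-|Y^\top|^2)}{H^3},
\]
and by minimality the integral of this function is a boundary term of size
$O(1)$. Since $\int t^2|f-1|H^{-3}=O(1)$ as well, we obtain
\begin{equation}\label{eq:logdiv}
\begin{split}
\int f\,\frac{|Y^\top|^2-t^2}{H^3}
&=\int\frac{|Y^\perp|^2+(f-1)|Y^\top|^2}{H^3}+O(1)\\
&=\Big(\frac1{16}-\frac18\Big)\int_{|z|<a}
\frac{|z|^4\,dz}{(t^2+|z|^2)^3}+O(1)
=-\frac\pi8\log\frac1t+O(1).
\end{split}
\end{equation}

\smallskip\noindent\textbf{Step 3.} \emph{Conclusion.} Let
$\varphi=H^{-1}-(t^2+a^2)^{-1}$ on $S_a$, extended by zero, and let
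$\psi_j=\varphi\chi_j$. Then $|D\psi_j|=|\nabla\varphi||\chi_j|$. On $S_a$ we
have
\[
H|\nabla\varphi|^2=\frac{4|Y^\top|^2}{H^3},\qquad
\frac1{H^2}-\frac{2}{a^2H}\le\varphi^2\le\frac1{H^2}.
\]
Since $t^2\int H^{-2}=O(1)$, formula \eqref{eq:logdiv} gives
\[
\sum_j\Big(\int H|D\psi_j|^2-4t^2\int\frac{|\psi_j|^2}H\Big)
\le-16\pi\log\frac1t+O(1).
\]
We fix a universal $t\in(0,\frac12)$ for which the right-hand side is at most
$-1$. The quantity $4t^2\sum_j\int|\psi_j|^2/H$ is then bounded by a universal
constant. So, for a small universal $\delta_1$, one of the $\psi_j$ satisfies
the required inequality. We may also assume $2\delta_1\le t^2/(t^2+a^2)$.
\end{proof}

For the rest of the article we set $\delta=\delta_1^2$.

\begin{proposition}\label{prop:peak}
There exists $d_0=d_0(g)>0$ with the following property. Let $\Sigma_0$ and
$\cX$ be as in Proposition~\ref{prop:hardy}. Let $p\in\Sigma$, $x=X(p)$ and
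$d\le d_0$ be such that
\[
|A|(p)=\frac1d,\qquad|A|\le\frac2d\ \text{ on }X^{-1}(B_d(x)),\qquad
X^{-1}(B_d(x))\subset\Sigma_0 .
\]
Then there are $0<s\le d^2/4$ and a non-zero $\chi\in\cX$ with
$(m_{x,s}\chi,\chi)_{x,s}\ge\delta\|\chi\|_{x,s}^2$.
\end{proposition}

\begin{proof}
Let $s=(td/\lambda(x))^2$. Since $\lambda\ge1$, we have $s\le d^2/4$, and the
intrinsic ball of radius $d$ about $p$ lies in $X^{-1}(B_d(x))$. We claim
that, if $d_0$ is small, there is a non-zero Lipschitz spinor $\psi$ supported
in this intrinsic ball with
\begin{equation}\label{eq:violate}
\int h|D\psi|^2\le(1-\delta_1)\,\tau^2\|\psi\|_{x,s}^2,
\qquad m\ge\delta_1\ \text{ on }\operatorname{supp}\psi .
\end{equation}

Suppose that the claim fails along a sequence of surfaces and points with
$d\to0$. We rescale $g$ by $d^{-2}$, work in normal coordinates at $x$, and
trivialize $\Sp$ by radial parallel transport. A subsequence of the intrinsic
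unit balls converges locally smoothly to a minimal immersion $Y:S\to\R^4$ that
satisfies \eqref{eq:model}. The coefficients of $D$ converge as well. Since
$\lambda(x)\rho_x/d\to|Y|$, we have
\[
\frac{\lambda(x)}{d^2}\,h\to H,\qquad\frac{\lambda(x)}{d}\,\tau\to2t,\qquad
m\to\frac{t^2}H .
\]
We transplant the spinor of Lemma~\ref{lem:euclid} by means of the graphical
parametrizations. After multiplication by $\lambda(x)/d^2$, the quantities
$\int h|D\psi|^2$ and $\tau^2\|\psi\|_{x,s}^2$ converge to
$\int_SH|D\psi|^2$ and $4t^2\int_S|\psi|^2/H$. So \eqref{eq:violate}
eventually holds, a contradiction.

Now let $\chi$ be the $(\cdot,\cdot)_{x,s}$-orthogonal projection of $\psi$
onto $\cX$; we omit the subscripts. By \eqref{eq:H1} and \eqref{eq:violate},
$\|\chi\|^2\ge\delta_1\|\psi\|^2>0$. Denote by $\mathbf 1$ the characteristic
function of $\operatorname{supp}\psi$. Then
\[
\|\chi\|^2=(\psi,\chi)\le\|\psi\|\,\|\mathbf 1\chi\|
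\le\delta_1^{-1/2}\|\chi\|\,\|\mathbf 1\chi\| .
\]
We conclude that
$(m\chi,\chi)\ge\delta_1\|\mathbf 1\chi\|^2\ge\delta_1^2\|\chi\|^2$.
\end{proof}

\section{Area bound and compactness}\label{sec:proofs}

We say that $p\in\Sigma$ is \emph{$r$-regular} if $|A|\le1/r$ on all of
$X^{-1}(B_r(X(p)))$, and \emph{$r$-singular} otherwise. The next statement
bounds the area of both sets inside a stable ball.

\begin{proposition}\label{prop:local}
Let $c_1=\min\{1/6,\sqrt\delta/2,d_0/2\}$. Assume that $B_{3L}(x_0)$ is
stable, with $L\le1$, and let $0<r\le c_1L$. Let $\Sigma_{\rm sing}$ and
$\Sigma_{\rm reg}$ be the sets of $r$-singular and of $r$-regular points in
$X^{-1}(B_{L/2}(x_0))$. Then
\begin{align}
\area(\Sigma_{\rm sing})&\le
CI\Big(\frac rL\Big)^{\delta}\log\Big(\frac2r\Big)\area(\Sigma),
\label{eq:sing}\\
\area(\Sigma_{\rm reg})&\le CI\,r^{-2}.\label{eq:reg}
\end{align}
\end{proposition}

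\begin{proof}
Let $\cX$ and $F$ be associated to the ball as in Section~\ref{sec:macro}, and
set
\[
U(x)=\int\frac{F}{r^2+\rho_x^2},\qquad x\in S^4 .
\]

\smallskip\noindent\textbf{Step 1.} \emph{Singular points.} Let
$p\in\Sigma_{\rm sing}$ and $x=X(p)$. Let $p'$ maximize $(3r-\rho_x)|A|$ on
$\Sigma$; the maximum is larger than $2$. Set $x'=X(p')$ and $d=1/|A|(p')$, so
that $2d<3r-\rho_x(x')$.

On $B_d(x')$ we have $3r-\rho_x\ge\frac12(3r-\rho_x(x'))$. Hence $|A|\le2/d$
on $X^{-1}(B_d(x'))$. Moreover $d<3r/2\le d_0$ and
$B_d(x')\subset B_{3r}(x)\subset B_L(x_0)$.

We can thus apply Proposition~\ref{prop:peak} at $p'$, and it provides a scale
$s_0\le d^2/4\le r^2$. Corollary~\ref{cor:growth} then gives
$U(x')\ge c(L/r)^\delta$. Since $r^2+\rho_x^2\le19(r^2+\rho_{x'}^2)$, we
deduce that
\[
U(X(p))\ge c\,(L/r)^\delta\qquad\text{for all }p\in\Sigma_{\rm sing}.
\]
On the other hand, by Fubini's theorem, \eqref{eq:log} and \eqref{eq:F},
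\[
\int U\circ X\le CI\area(\Sigma)\log\frac2r .
\]
This proves \eqref{eq:sing}.

\smallskip\noindent\textbf{Step 2.} \emph{Regular points.} Let
$p\in\Sigma_{\rm reg}$ and $x=X(p)$. By the curvature bound there is
$c_2=c_2(g)\in(0,1)$ such that the component $\Sigma_p$ of
$X^{-1}(B_{c_2r}(x))$ containing $p$ is a graph of area at most $Cr^2$.

Let $\xi$ be a unit spinor on $B_{c_2r}(x)$ that is parallel along the
geodesics issuing from $x$, so that $|\bn\xi|\le C\rho_x$. Let $\eta$ be a
cutoff function supported in $B_{c_2r}(x)$, equal to $1$ on $B_{c_2r/2}(x)$,
with $|\bn\eta|\le C/r$. Define $\psi=\eta\xi$ on $\Sigma_p$ and $\psi=0$
elsewhere. Then $|D\psi|\le C\rho_x/r^2$. Hence
$\|D\psi\|_{x,s}^2\le Cr^{-2}$, uniformly in $s$.

By \eqref{eq:H2}, for each $s>0$ there is $\chi_{(s)}\in\cX$ with
\[
\int\frac{|\psi-\chi_{(s)}|^2}{s+\rho_x^2}\le Cr^{-2}.
\]
For $s\le1$ these spinors are bounded in $L^2$, and $\cX$ is
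finite-dimensional. So along a sequence $s\to0$ they converge to some
$\chi\in\cX$. By Fatou's lemma,
\[
\int\frac{|\psi-\chi|^2}{\rho_x^2}\le Cr^{-2}.
\]
It follows that $\int|\chi|^2\le Cr^{-2}$. Furthermore, $\rho_x^{-2}$ is not
integrable near $p$ and $\psi-\chi$ is continuous, so $|\chi(p)|=|\psi(p)|=1$.
By \eqref{eq:F} we obtain $F(p)\ge cr^2$. Integrating over $\Sigma_{\rm reg}$
proves \eqref{eq:reg}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:area}]
Let $J=1+I$. For $L\le1$, cover $S^4$ by at most $CL^{-4}$ balls
$B_{L/2}(x_l)$. Among the balls $B_{3L}(x_l)$ that are unstable, pick a
maximal disjoint family. It has at most $I$ members. So the balls
$B_{L/2}(x_l)$ with $B_{3L}(x_l)$ unstable are covered by at most $I$ balls of
radius $7L$. By \eqref{eq:mono}, the preimage of their union has area at most
$CIL^2\area(\Sigma)$. We take $L=cJ^{-1/2}$, with $c$ so small that this is at
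most $\frac14\area(\Sigma)$.

To each of the remaining balls we apply Proposition~\ref{prop:local} with
$r=\varepsilon L$, where $\varepsilon\le c_1$. Since
$\log(2/r)\le Cr^{-\delta/2}$, the $r$-singular points over these balls have
total area at most
\[
CL^{-4}J\,\varepsilon^{\delta/2}L^{-\delta/2}\area(\Sigma)
\le CJ^4\varepsilon^{\delta/2}\area(\Sigma).
\]
We take $\varepsilon=cJ^{-8/\delta}$, with $c$ so small that this too is at
most $\frac14\area(\Sigma)$. The rest of $\Sigma$ is estimated by
\eqref{eq:reg}:
\[
\tfrac12\area(\Sigma)\le CL^{-4}J(\varepsilon L)^{-2}\le CJ^{4+16/\delta}.
\]
This proves the theorem with $\gamma=4+16/\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cpt}]
Let $X_j$ be the immersions and let $I$ bound their indices. By
Theorem~\ref{thm:area} the areas are uniformly bounded. By Allard's
compactness theorem \cite{All}, a subsequence converges to a stationary
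integral varifold.

Fix a countable base of the topology of $S^4$ consisting of balls. By a
diagonal argument we may assume two things for each ball $B$ of the base.
First, $B$ is either stable for all large $j$ or unstable for all large $j$.
Second, $\sup_{X_j^{-1}(B)}|A|$ has a limit in $[0,\infty]$.

Let $\mathcal S$ be the set of points all of whose basic neighborhoods are
eventually unstable. It has at most $I$ elements. Let $\cK$ be the closed set
of points all of whose basic neighborhoods have infinite limit. Outside $\cK$,
area and curvature are locally uniformly bounded. So, after passing to a
further subsequence, the convergence there is locally smooth and graphical,
with finite multiplicity.

It remains to estimate the dimension of $\cK$. Let $x_0\notin\mathcal S$, and
choose $L\le1$ such that $B_{3L}(x_0)$ is eventually stable. Given
$r\le c_1L$, let $z_1,\dots,z_M\in\cK\cap B_{L/4}(x_0)$ have mutual distances
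at least $4r$. For large $j$ there are points $p_l\in\Sigma_j$ with
$X_j(p_l)\in B_{r/2}(z_l)$ and $|A|(p_l)>1/r$.

The sets $X_j^{-1}(B_r(X_j(p_l)))$ are disjoint, lie in
$X_j^{-1}(B_{L/2}(x_0))$ and consist of $r$-singular points. Each has area at
least $cr^2$. By \eqref{eq:sing},
\[
M\le C'r^{\delta-2}\log\frac2r ,
\]
with $C'$ independent of $r$. Hence $\cK\cap B_{L/4}(x_0)$ has upper Minkowski
dimension at most $2-\delta$. Countably many such balls cover
$S^4\setminus\mathcal S$, and the conclusion follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fb}]
By the reflection principle, the double $\check\Sigma$ of a free boundary
minimal surface $\Sigma$ is a closed immersed minimal surface in $(S^4,g)$.
The reflection splits its normal fields into even and odd ones, and this
splitting is $Q$-orthogonal.

The equator is totally geodesic, so the second variation of $\Sigma$ has no
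boundary term. On each of the two summands, restriction to $\Sigma$ is
therefore injective and halves $Q$. Thus $\ind(\check\Sigma)\le2\ind(\Sigma)$,
and we apply Theorem~\ref{thm:area} to $\check\Sigma$.
\end{proof}

\end{document}
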